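\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\ep{\epsilon}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}

\title{Knotted characteristics and symplectic non-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed characteristic of Conley--Zehnder index $3$ on the boundary of a uniformly convex domain in $\R^4$ is unknotted and has self-linking number $-1$. This was known under a curvature pinching condition, and for characteristics of minimal action. The statement fails for dynamically convex domains, so it is a topological obstruction to symplectic convexity. We deduce that every dynamically convex toric domain, the ball included, is a $C^1$-limit of dynamically convex domains whose flows are not even topologically equivalent to the flow on any convex hypersurface. We also give explicit transverse links that occur as closed characteristics on dynamically convex hypersurfaces, but never on uniformly convex ones.
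\end{abstract}

\maketitle

\section{Introduction}

A star-shaped domain in $\R^4\,(\simeq\C^2)$ is a compact domain $X$ whose boundary is smooth and transverse to the radial vector field. Let $J$ be multiplication by $i$, and put
\[ \omega(u,v)=\langle Ju,v\rangle,\qquad \lambda_x=\tfrac12\,\omega(x,\cdot). \]
Then $\lambda$ restricts to a contact form on $\partial X$, with contact structure $\xi$. Its Reeb orbits are the \emph{characteristics} of $\partial X$. A closed characteristic $\gamma$, always taken to be simple, is a transverse knot and has a self-linking number $\slk(\gamma)$. We call $\gamma$ a \emph{Hopf orbit} if it is unknotted and $\slk(\gamma)=-1$. A global trivialization of $\xi$ gives $\gamma$ a rotation number $\rho(\gamma)$, counted in full turns, and a Conley--Zehnder index $\CZ(\gamma)$. For degenerate orbits we use the lower semicontinuous extension of the index. Thus $\CZ(\gamma)\geq3$ if and only if $\rho(\gamma)>1$, and an orbit with $1<\rho(\gamma)<2$ is nondegenerate of index $3$.

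The domain $X$ is \emph{uniformly convex} if the second fundamental form of $\partial X$ is positive definite. It is \emph{symplectically convex} if some symplectomorphism of $\R^4$ maps it to a convex domain, and \emph{dynamically convex} if all of its closed characteristics have index at least $3$.

\medskip

Hofer, Wysocki and Zehnder \cite{HWZ} proved that uniformly convex domains are dynamically convex, and it is a basic problem to find out what else convexity implies for the flow. Chaidez and Edtmair \cite{CE} found the first dynamically convex domains that are not symplectically convex, using an inequality between the Ruelle invariant, the volume and the minimal period. Dardennes, Gutt and Zhang \cite{DGZ} used this inequality to produce toric examples by elementary operations on the moment image. Further examples, detected by symplectic embedding obstructions, appear in \cite{DGRZ,CGH}. These criteria are quantitative, and the quantities in them change when the flow is reparametrized. So they leave open whether convexity restricts the orbits themselves more than dynamical convexity does. (Restrictions in the presence of a symmetry are studied in \cite{GM,AM}.)

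We show that it does. Our main result is the following.

\begin{thm}\label{thm-main}
Let $X\subset\R^4$ be a uniformly convex domain. Then every closed characteristic of index $3$ on $\partial X$ is a Hopf orbit. In particular, it bounds a disk-like global surface of section.
\end{thm}

The second sentence follows from the first by a theorem of Hryniewicz, recalled as Theorem \ref{thm-hry} below. Hainz \cite{Ha} proved Theorem \ref{thm-main} when the principal curvatures $k_1\leq k_2\leq k_3$ satisfy $k_3\leq k_1+k_2$ everywhere; see also \cite{HH}. Abbondandolo, Edtmair and Kang \cite{AEK} proved it without pinching for the characteristics of minimal action, which always have index $3$, and thereby answered a question from \cite{HWZ}. Their proof combines Clarke duality, Floer homology and holomorphic planes. Theorem \ref{thm-main} contains both results. We prove its first sentence using only the second variation of Clarke's dual action and the geometry of the chords of the orbit.

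\begin{cor}\label{cor-criterion}
If a star-shaped domain $X\subset\R^4$ is symplectically convex, then every nondegenerate closed characteristic of index $3$ on $\partial X$ is unknotted.
\end{cor}

\begin{proof}
Symplectomorphisms preserve characteristics and their indices. So we may assume that $X=\{H\leq1\}$ with $H$ convex and positively $2$-homogeneous. The domains $\{H+\ep|x|^2\leq1\}$ are uniformly convex. For small $\ep>0$ the orbit persists with the same index and knot type, and Theorem \ref{thm-main} applies.
\end{proof}

This criterion involves no constants, and a single orbit can violate it. In Section \ref{sec-operation} we describe an operation on toric domains that creates such an orbit. Call two hypersurfaces \emph{topologically equivalent} if some homeomorphism between them maps characteristics onto characteristics. It need not preserve time, orientations or contact structures.

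\begin{thm}\label{thm-equivalence}
Let $X_\Omega\subset\R^4$ be a dynamically convex toric domain. There are dynamically convex domains $\widehat X$, arbitrarily $C^1$-close to $X_\Omega$, such that:
\begin{itemize}
\item[(i)] $\partial\widehat X$ carries a knotted nondegenerate closed characteristic of index $3$;
\item[(ii)] the Ruelle invariant and the minimal period of $\widehat X$ are arbitrarily close to those of $X_\Omega$;
\item[(iii)] $\partial\widehat X$ is not topologically equivalent to the boundary of any smooth convex domain.
\end{itemize}
\end{thm}

\begin{rmk}
If $X_\Omega$ is a ball, then the Ruelle invariant, the volume, the minimal period and every symplectic capacity of $\widehat X$ are close to those of the ball. Nevertheless, by Corollary \ref{cor-criterion}, neither $\widehat X$ nor any domain sufficiently $C^2$-close to it is symplectically convex. Unlike the operations of \cite{DGZ}, ours does not preserve the torus symmetry.
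\end{rmk}

The two classes of domains can already be told apart by a pair of closed orbits, with no reference to their indices. For coprime $p,q\geq2$, present the positive $(p,q)$-torus knot as the standard closed braid on $p$ strands. Let $L_{p,q}$ be the oriented link formed by the braid axis and the $(2,n)$-cable of this knot, where
\begin{equation}\label{eq-n}
n=2(pq-p-q)+3 .
\end{equation}
For instance, $L_{2,3}$ consists of an unknot and the $(2,5)$-cable of the trefoil.

\begin{thm}\label{thm-link}
For all coprime $p,q\geq2$, the boundary of some dynamically convex domain carries a Hopf orbit $\beta$ and a closed characteristic $\gamma$ such that $\beta\cup\gamma$ is isotopic to $L_{p,q}$. No uniformly convex domain has this property.
\end{thm}

In particular, infinitely many transverse link types are realized by dynamically convex flows but by no uniformly convex one. The closest earlier result is due to Hryniewicz, Salom\~ao and Siefring \cite{HSS}, who found transverse knots that occur in no dynamically convex flow. Their obstruction applies equally to both classes.

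\begin{rmk}
Our results give necessary conditions for symplectic convexity, not a characterization. Also, the proof of Theorem \ref{thm-link} uses the assumption $\slk(\beta)=-1$, so we do not claim to exclude the smooth link type $L_{p,q}$ altogether.
\end{rmk}

\section{Polygon inequality}\label{sec-polygon}

In this section and the next, $X$ is uniformly convex and $\gamma$ is a closed characteristic on $\partial X$. The index of $\gamma$ depends only on the linearized holonomy of the characteristic foliation. Hence it does not change when $X$ is translated, and we are free to place the origin at any interior point. This freedom is what makes the following statement useful.

\begin{prop}\label{prop-polygon}
Suppose $\CZ(\gamma)=3$. Let $x_1,\dots,x_m$ be distinct points of $\gamma$, listed in the order of the flow, and let $g_1,\dots,g_m\in\R$ be weights with
\[ \sum_i g_i=0\qquad\text{and}\qquad\sum_i g_ix_i=0 . \]
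Then for every $y\in X$,
\begin{equation}\label{eq-polygon}
\sum_{i<j}g_ig_j\,\omega(x_i-y,\,x_j-y)\leq0 .
\end{equation}
The inequality is strict if $y$ is an interior point and some weight is nonzero.
\end{prop}

The left-hand side is twice the symplectic area of the closed polygon with successive edges $g_i(x_i-y)$.

\subsection{Second variation}
Assume that $0$ is an interior point, and write $X=\{H\leq1\}$ with $H$ positively $2$-homogeneous. Parametrize $\gamma$ by a solution $x:\R/T\Z\to\partial X$ of $\dot x=J\nabla H(x)$. The Hessian $A(t)=H''(x(t))$ is positive definite. The second variation of the dual action is the quadratic form
\[ Q(\eta)=\int_0^T\Big(\langle A^{-1}J\dot\eta,J\dot\eta\rangle-\omega(\eta,\dot\eta)\Big)\,dt,\qquad \eta\in W^{1,2}(\R/T\Z,\R^4). \]
The next lemma is classical. We recall its derivation to fix the normalization.

\begin{lemma}\label{lem-index}
The Morse index of $Q$ equals $\CZ(\gamma)-3$.
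\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the linearized flow in $\R^4$. By \cite[Theorem I.4.6]{Ek}, the Morse index of $Q$ is $\sum_{0<t<T}\dim\ker(\Phi(t)-I)$. Since $A>0$, all crossings of $\Phi$ are positive, so this sum equals $\CZ(\Phi)-2$.

By homogeneity, $\Phi$ preserves the splitting $\R^4={\rm span}(x,\dot x)\oplus\xi$, and it is the identity on the first summand in the frame $(x,\dot x)$. This frame extends over the simply connected manifold $\partial X$, and the constant path in ${\rm Sp}(2)$ has index $-1$. Hence $\CZ(\Phi)=\CZ(\gamma)-1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-polygon}}
By continuity it suffices to treat an interior point $y$. The conditions on the weights are invariant under translation, so we may take $y=0$. Write $x_i=x(t_i)$ with $0<t_1<\dots<t_m<T$, and define on $[0,T]$
\[ f(t)=\sum_{t_i\leq t}g_i,\qquad P(t)=\sum_{t_i\leq t}g_ix_i,\qquad \eta=fx-P . \]
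The jumps of $fx$ and $P$ cancel, and $\eta(0)=\eta(T)=0$. So $\eta$ is a Lipschitz loop with $\dot\eta=f\dot x$.

Euler's identities give $J\dot x=-Ax$ and $\langle Ax,x\rangle=\omega(x,\dot x)=2$. Therefore
\[ \langle A^{-1}J\dot\eta,J\dot\eta\rangle=2f^2\qquad\text{and}\qquad\omega(\eta,\dot\eta)=2f^2-\omega(P,\dot\eta). \]
The Hessian has dropped out, and we obtain
\[ Q(\eta)=\int_0^T\omega(P,\dot\eta)\,dt=-\sum_j\omega\big(g_jx_j,\eta(t_j)\big)=-\sum_{i<j}g_ig_j\,\omega(x_i,x_j). \]
By Lemma \ref{lem-index} we have $Q\geq0$, which proves \eqref{eq-polygon}.

If $Q(\eta)=0$, then $\eta$ lies in the kernel of the semidefinite form $Q$. This means that $A^{-1}J\dot\eta+\eta$ is constant. Hence $f\dot x$ has no jumps, and all the weights vanish. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

Let $\CZ(\gamma)=3$, and let $x(t)$ be any regular parametrization of $\gamma$ in the direction of the flow. Then $\dot x$ is a positive multiple of $J\nu$, where $\nu$ is the outward normal. Uniform convexity therefore gives
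\begin{equation}\label{eq-convex}
\omega\big(\dot x(t),\,z-x(t)\big)>0\quad\text{for all } z\in X\setminus\{x(t)\},\qquad\omega(\dot x,\ddot x)>0 .
\end{equation}

\subsection{Step one: $\gamma$ is unknotted}
We project $\partial X$ from a point of $\gamma$ and show that the resulting long knot has a descending diagram. The use of collinear points to detect knottedness goes back to Pannwitz \cite{Pa}.

Let $t\in\R/\Z$, and translate $X$ so that $x(0)=0$. Put $v=\dot x(0)$ and $h=\omega(v,\cdot)$. Then $\ker h=T_0\partial X$, and $h>0$ on $X\setminus\{0\}$. The map $z\mapsto z/h(z)$ is a diffeomorphism from $\partial X\setminus\{0\}$ to the affine $3$-space $E=\{h=1\}$. It takes $\gamma\setminus\{0\}$ to the properly embedded curve
\[ c(t)=\frac{x(t)}{h(x(t))},\qquad 0<t<1 . \]
Note that $v$ is parallel to $E$ and that $\omega(v,c(t))=1$.

\begin{lemma}\label{lem-descending}
Suppose that $\dot c(t)=\sigma v$ for some $t$, or that $c(b)-c(a)=\sigma v$ for some $a<b$. Then $\sigma<0$.
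\end{lemma}

\begin{proof}
In the first case, $-\sigma=\omega(c,\dot c)=\omega(x,\dot x)/h(x)^2$. This is positive by \eqref{eq-convex} with $z=0$.

In the second case $\sigma\neq0$, because $c$ is injective. For small $\ep>0$, give the points $x(\ep)$, $x(a)$, $x(b)$ the weights
\[ -\frac{\sigma}{\ep},\qquad-\frac{1}{h(x(a))},\qquad\frac{1}{h(x(b))} . \]
Their weighted sum is $-\sigma v-c(a)+c(b)+O(\ep)=O(\ep)$, and it lies in the linear span of $\gamma$. Cancel it by adding weights of size $O(\ep)$ at fixed points of $\gamma$ that form a basis of this span. Finally, give $x(0)=0$ the weight that makes the total weight zero.

Apply \eqref{eq-polygon} with $y=0$. The point $x(0)$ contributes nothing, and letting $\ep\to0$ gives
\[ 0\geq\omega(-\sigma v,-c(a))+\omega(-\sigma v,c(b))+\omega(-c(a),c(b))=\sigma-\sigma+\sigma=\sigma . \qedhere\]
\end{proof}

By Lemma \ref{lem-descending}, the curve $c_s(t)=c(t)-stv$ is an injective immersion for every $s\geq0$. These curves form an isotopy of proper embeddings with bounded velocity, which extends to an ambient isotopy of $E$.

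Choose a linear functional $\ell$ with $\ell(v)=1$. Near $t=0$ we have $\ell(x(t))=t+O(t^2)$ and $h(x(t))=kt^2+O(t^3)$, where $k>0$ by \eqref{eq-convex}. Hence $\ell\circ c$ runs from $+\infty$ to $-\infty$, and its derivative is negative near both ends of $(0,1)$. For large $s$, the derivative of $\ell\circ c_s$ is then negative everywhere, so $c_s$ is a graph over a line.

It follows that the complement of $c$ in $E$ has fundamental group $\Z$. This complement is diffeomorphic to $\partial X\setminus\gamma$, so $\gamma$ is unknotted.

\subsection{Step two: $\slk(\gamma)=-1$}
Now let the origin be an interior point, and parametrize $\gamma$ by $\theta\in\R/2\pi\Z$. By Whitney's theorem on even functions,
\[ x(\theta)=F_0(\cos\theta)+\sin\theta\,F_1(\cos\theta) \]
for smooth maps $F_0,F_1:[-1,1]\to\R^4$. On the closed unit disk, define
\[ F(a,b)=F_0(a)+b\,F_1(a). \]
For $0<\theta<\pi$, this maps the segment $\{a=\cos\theta\}$ affinely onto the chord from $x(-\theta)$ to $x(\theta)$. So $F$ maps the boundary circle to $\gamma$ and the open disk into the interior of $X$.

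\begin{lemma}\label{lem-disk}
The map $F$ is an embedding, and $F^*\omega>0$.
\end{lemma}

\begin{proof}
Away from $(\pm1,0)$, write $F=(1-r)x(-\theta)+rx(\theta)$ with $r\in[0,1]$. The coordinates $(r,\theta)$ are positively oriented. With $d=x(\theta)-x(-\theta)$, inequality \eqref{eq-convex} gives
\[ \omega(\partial_rF,\partial_\theta F)=(1-r)\,\omega(\dot x(-\theta),d)+r\,\omega(\dot x(\theta),-d)>0 . \]
At $(\pm1,0)$ we have $\partial_aF=\mp\ddot x$ and $\partial_bF=\pm\dot x$, so $\omega(\partial_aF,\partial_bF)=\omega(\dot x,\ddot x)>0$.

It remains to see that the chords are disjoint. Suppose that the chords belonging to $\theta<\theta'$ meet at $y$. Then $y$ is an interior point of $X$, and
\[ y=(1-r)x(-\theta)+rx(\theta)=r'x(\theta')+(1-r')x(2\pi-\theta') \]
with $0<r,r'<1$. The four points appear here in the order of the flow. Give them the weights $1-r$, $r$, $-r'$, $-(1-r')$. The vectors $g_i(x_i-y)$ then have the form $e,-e,e',-e'$, so the left-hand side of \eqref{eq-polygon} vanishes. This contradicts the strict inequality in Proposition \ref{prop-polygon}.
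\end{proof}

The self-linking number now follows from the usual adjunction argument. Let $D$ be the image of $F$ and let $N$ be its symplectic normal bundle. Since $D$ is symplectic and $\gamma$ is a characteristic, $D$ is transverse to $\partial X$, and $N|_\gamma$ is a complement of $\dot x$ in $T\partial X$. A trivialization of $N$ over $D$ pushes $D$ off itself, so it induces the Seifert framing of $\gamma$.

Along $\gamma$ we have two frames of $\R^4$. One consists of $(\partial_aF,\partial_bF)$ and the frame of $N$. The other consists of $(x,\dot x)$ and the global frame of $\xi$. Both are null-homotopic, since they extend over $D$ and over $\partial X$ respectively. Deform $x$ linearly to an outward tangent vector of $D$. The pair $(x,\dot x)$ spans a symplectic plane throughout, and it becomes a frame of $TD$ that makes one positive turn relative to $(\partial_aF,\partial_bF)$. So the global frame of $\xi$ makes one negative turn relative to the frame of $N$. That is, $\slk(\gamma)=-1$.

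Thus $\gamma$ is a Hopf orbit. Since $X$ is dynamically convex, the following result completes the proof of Theorem \ref{thm-main}.

\begin{thm}[{Hryniewicz \cite[Theorem 1.7]{Hr1}}]\label{thm-hry}
On the boundary of a dynamically convex domain in $\R^4$, every Hopf orbit is the binding of an open book whose pages are disk-like global surfaces of section.
\end{thm}

\section{Proof of Theorem \ref{thm-equivalence}}\label{sec-operation}

Write $X_\Omega=\{(w_1,w_2)\in\Omega\}$, where $w_j=\pi|z_j|^2$, and let $\theta_j=\arg z_j$. By \cite[Proposition 1.8]{GHR}, $X_\Omega$ is dynamically convex if and only if both components of the outward normal $(\nu_1,\nu_2)$ are positive along the closed profile curve of $\Omega$. The Reeb vector field is a positive multiple of $\nu_1\partial_{\theta_1}+\nu_2\partial_{\theta_2}$.

For a closed characteristic $\gamma$, we denote by
\[ \rho_0(\gamma)=\rho(\gamma)+\slk(\gamma) \]
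its rotation number relative to the Seifert framing.

\subsection{The unwinding operation}\label{ssec-unwinding}
We slow down the transverse rotation in a thin tube around a torus knot. This is a small-scale version of the negative twists used in \cite{ABHS}.

First make a $C^1$-small change of the profile curve, away from the axes, so that it contains a segment of a line $pw_1+qw_2=T$ with $p,q\geq2$ coprime. This is possible because such ratios $p/q$ are dense in $(0,\infty)$, and it preserves dynamical convexity.

Let $U$ be the part of the boundary lying over the open segment. Every orbit in $U$ is a $(p,q)$-torus knot of period $T$, and two such orbits link $pq$ times. The linearized flow in $\R^4$ is the loop ${\rm diag}(e^{2\pi ipt/T},e^{2\pi iqt/T})$. So these orbits have
\[ \rho=p+q,\qquad\rho_0=pq,\qquad\slk=pq-p-q . \]

Fix an orbit $\kappa\subset U$. The flow on $U$ is a free circle action, so by Darboux's theorem on the quotient, $\kappa$ has a neighborhood with coordinates $(t,\zeta)\in\R/\Z\times\C$ in which
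\[ \lambda=T\,dt+s\,d\varphi,\qquad s=\pi|\zeta|^2,\quad\varphi=\frac{\arg\zeta}{2\pi} . \]
Put $k=p+q-\frac32$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac13]$ and vanishes on $[\frac23,\infty)$. For small $\delta>0$, define
\[ r(s)=k\,\chi(s/\delta),\qquad f(s)=\exp\left(-\int_s^\delta\frac{r(\sigma)}{T-\sigma r(\sigma)}\,d\sigma\right) \]
on the tube $\{s\leq\delta\}$, and extend $f$ by $1$. Let $\widehat X$ be the star-shaped domain bounded by $\{\sqrt{f(x)}\,x\mid x\in\partial X_\Omega\}$. Since $f-1=O(\delta)$ and $df=O(\sqrt\delta)$, this is a $C^1$-small perturbation. We identify the two boundaries radially, so that the new contact form is $f\lambda$.

In the tube, the kernel of $d(f\lambda)$ is spanned by $(sf)'\partial_t-Tf'\partial_\varphi$. By the choice of $f$, this is a positive multiple of
\begin{equation}\label{eq-flow}
\partial_t-r(s)\,\partial_\varphi .
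\end{equation}
The Cartesian frame of the disks $\{t={\rm const}\}$ is invariant under the old flow. Hence, in each circuit of the tube, it makes $p+q$ turns relative to the global frame. The new flow preserves $\partial_\varphi$, and it is a rigid rotation near $\kappa$. So a closed orbit at level $s$ that makes $m$ circuits has
\[ \rho=m\big(p+q-r(s)\big)\geq\tfrac32\,m>1 . \]
The orbits outside the tube have not changed. Therefore $\widehat X$ is dynamically convex. The core $\kappa$ is knotted and now has $\rho(\kappa)=\frac32$, which proves (i).

For (ii), recall that the Ruelle invariant is the integral of the asymptotic rotation rate against the contact volume. For a toric domain it is the sum of the two intercepts of $\Omega$ \cite{DGZ}. The minimal period of a dynamically convex toric domain is the minimum of $w_1+w_2$ on the profile curve. So the first perturbation changes both quantities as little as we like. The second perturbation takes place in an invariant set of volume $O(\delta)$. There the rotation rate is bounded independently of $\delta$, and the periods have the form $m(T+O(\delta))$. This proves (ii).

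For later use, we note that
\begin{equation}\label{eq-rho0}
\rho_0(\kappa)=pq-p-q+\tfrac32=\tfrac n2 ,
\end{equation}
with $n$ as in \eqref{eq-n}. By \eqref{eq-flow}, every orbit other than $\kappa$ in the inner tube $\{s\leq\delta/3\}$ is a $(2,n)$-cable of $\kappa$.

\subsection{Topological equivalence}
To prove (iii), we show that a topological equivalence must preserve $\rho(\kappa)$. We use the following form of the Schwartzman--Fried--Sullivan criterion.

\begin{thm}[\cite{Fr,Hr2}]\label{thm-fried}
Let $\gamma$ be a closed orbit of a smooth nonsingular flow on an oriented $3$-sphere. Suppose that its rotation number relative to the Seifert framing is positive, and that every invariant probability measure on its complement has positive asymptotic linking number with $\gamma$. Then $\gamma$ is the oriented binding of an open book whose pages are positively transverse to the flow.
\end{thm}

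\begin{lemma}\label{lem-positive}
Let $C$ be the closure of a characteristic of $\partial\widehat X$ other than $\kappa$. Then $C$ is disjoint from $\kappa$, and there is a continuous map $\vartheta:C\to\R/\Z$ that represents the class $\lk(\cdot,\kappa)$ and increases strictly along the flow.
\end{lemma}

\begin{proof}
In the tube, take $\vartheta=pq\,t+\varphi$. Its derivative along \eqref{eq-flow} is $pq-r(s)>0$. The remaining orbits in $U$ are closed and link $\kappa$ exactly $pq$ times. The complement of $U$ consists of two solid tori around the coordinate circles, and on these we take $q\theta_1/2\pi$ and $p\theta_2/2\pi$ respectively.
\end{proof}

Suppose that $\psi:\partial\widehat X\to\partial X'$ is a topological equivalence, where $X'$ is smooth and convex with $0$ in its interior. Put $\kappa'=\psi(\kappa)$. For the moment, orient $\partial X'$ so that $\psi$ preserves orientation. By connectedness, $\psi$ either preserves the direction of all orbits or reverses the direction of all orbits. In both cases it preserves linking numbers of pairs of orbits. We check the hypotheses of Theorem \ref{thm-fried} for $\kappa'$.

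The images of the cables near $\kappa$ are closed orbits that go twice around a thin tubular neighborhood of $\kappa'$ and link it $n$ times. Take a sequence of them converging to $\kappa'$, and rescale their normal displacements. A subsequence converges to a nonzero solution of the transverse linearized flow. This solution closes up after two circuits and winds $n$ times relative to the Seifert framing. Hence
\begin{equation}\label{eq-rho0prime}
\rho_0(\kappa')=\tfrac n2>0 .
\end{equation}

Next, let $C$ and $\vartheta$ be as in Lemma \ref{lem-positive}. The function $\vartheta\circ\psi^{-1}$ is strictly monotone along the flow on the compact invariant set $\psi(C)$, so it changes by a definite amount in each unit of time. Thus the linking of every orbit in $\partial X'\setminus\kappa'$ with $\kappa'$ grows at a positive linear rate. By the ergodic theorem, every invariant probability measure on $\partial X'\setminus\kappa'$ links $\kappa'$ positively.

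Let $\Sigma$ be a page given by Theorem \ref{thm-fried}. The form $d\lambda$ does not vanish on the interior of $\Sigma$, and $\int_\Sigma d\lambda=\int_{\kappa'}\lambda>0$. So the orientation that we chose on $\partial X'$ is the contact orientation.

As a fiber surface of a $(p,q)$-torus knot, $\Sigma$ has Euler characteristic $p+q-pq$. Projection along the Reeb vector field identifies $\xi$ with $T\Sigma$ over the interior of $\Sigma$. The Poincar\'e--Hopf theorem then gives $\slk(\kappa')=pq-p-q$. Together with \eqref{eq-rho0prime}, this yields $\rho(\kappa')=\frac32$.

So $\kappa'$ is a knotted nondegenerate closed characteristic of index $3$ on a convex hypersurface. This contradicts Corollary \ref{cor-criterion}, and the proof of Theorem \ref{thm-equivalence} is complete. \qed

\section{Proof of Theorem \ref{thm-link}}\label{sec-link}

Apply the unwinding operation to the ellipsoid $\{pw_1+qw_2\leq T\}$, and let $Y_0$ be the resulting dynamically convex hypersurface. Let $\beta_0=Y_0\cap\{z_1=0\}$, and let $\gamma_0\neq\kappa$ be an orbit in the inner tube. Then $\beta_0$ is a Hopf orbit and $\beta_0\cup\gamma_0$ is isotopic to $L_{p,q}$. This proves the first assertion. We take $\delta$ so small that $\theta_1$ still increases along the flow on $Y_0\setminus\beta_0$.

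For the second assertion, suppose that the boundary $Y_1$ of a uniformly convex domain carries such a pair $\beta_1,\gamma_1$. We show that the cable $\gamma_1$ forces the existence of its core, with index $3$. The idea is that of braid Floer homology \cite{BGVW}. We verify directly the compactness that it requires.

\subsection{Reduction to the plane}\label{ssec-plane}
Let $\tau\in\{0,1\}$. The orbit $\beta_\tau$ binds an open book of disk-like global surfaces of section. For $\tau=1$ this is Theorem \ref{thm-hry}, and for $\tau=0$ we use the level sets of $\theta_1$. Identify $Y_\tau\setminus\beta_\tau$ with $\R/\Z\times\mathbb D$, where $\mathbb D$ is an open disk, so that the pages are the fibers and the circles $\R/\Z\times\{\rm pt\}$ are pairwise unlinked. For $\tau=0$, use the coordinates $(\theta_1/2\pi,z_2)$ of the ellipsoid. After reparametrization, the flow is generated by a complete vector field $\partial_t+Z_t$, and it preserves the area forms that $d\lambda$ induces on the pages.

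Along a small meridian of $\beta_\tau$, the radial vector of the pages turns once relative to the global frame of $\xi$. So the index of a closed orbit with $p$ strands is
\begin{equation}\label{eq-shift}
\CZ=\CZ_{\mathbb D}+2p ,
\end{equation}
where $\CZ_{\mathbb D}$ is computed in the constant frame of $\mathbb D$.

Choose closed round disks $D_1\subset D_2\subset\mathbb D$, centered at $0$, with the following properties. The solid torus $K=\R/\Z\times D_1$ contains $\gamma_\tau$, and every trajectory starting in $K$ stays in the interior of $\R/\Z\times D_2$ for times in $[-p,p]$. Write the area form of the page at time $t$ as $\alpha_t(a,b)\,da\wedge db$. The maps
\[ (a,b)\longmapsto\Big(a,\int_0^b\alpha_t(a,b')\,db'\Big) \]
form a loop of area-preserving embeddings of $D_2$ into $\C$, and this loop is isotopic to the constant inclusion. In these coordinates the flow is Hamiltonian. We extend its Hamiltonian to a compactly supported function $H_\tau$ on $\R/\Z\times\C$. By construction, every $p$-periodic orbit of $H_\tau$ that meets (the image of) $K$ comes from a closed characteristic of $Y_\tau$.

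The knot $\gamma_\tau$ becomes an orbit $y_\tau$ of minimal period $2p$. Isotopic links of the form ``axis and closed braid'' come from conjugate braids \cite{Mo}. So $y_0$ and $y_1$ are joined by a smooth isotopy $y_\tau$, $\tau\in[0,1]$, of closed braids on $2p$ strands. Choose a smooth path $H_\tau$ of $1$-periodic Hamiltonians from $H_0$ to $H_1$, all supported in one disk $B$ centered at $0$, such that $y_\tau$ is an orbit of $H_\tau$. This is possible because the condition only prescribes the gradient of $H_\tau$ along the braid.

\subsection{Winding numbers}
Call a continuous loop $x:\R/p\Z\to\C$ \emph{admissible} for $\tau$ if, for all $t$,
\[ x(t)\neq x(t+l)\quad(l=1,\dots,p-1)\qquad\text{and}\qquad x(t)\neq y_\tau(t+j)\quad(j\in\Z). \]
Such a loop is a closed braid on $p$ strands, disjoint from the braid $y_\tau$. Let $W_j(x)$ be the winding number of $x(t)-y_\tau(t+j)$ over $0\leq t\leq2p$. It depends only on $j$ modulo $p$, and $W_0+\dots+W_{p-1}$ is the linking number of the two closed braids.

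Parametrize the core $\kappa$ so that $\kappa(t)$ is close to $y_0(t)$. Two different strands of $\kappa$ turn around each other $q$ times in time $p$. Since $\lk(\kappa,\gamma_0)=n$, the core satisfies
\begin{equation}\label{eq-winding}
W_1=\dots=W_{p-1}=2q,\qquad W_0=n-2q(p-1)=3-2p .
\end{equation}
In particular, $W_0$ differs from all the other $W_j$.

Let $\mathcal C_\tau$ be the set of admissible loops that satisfy \eqref{eq-winding} and that, as closed braids on $p$ strands, are isotopic to $\kappa$. These two conditions are locally constant on the open set of admissible pairs $(\tau,x)$.

\begin{lemma}\label{lem-orbits}
For $\tau\in\{0,1\}$, every orbit of $H_\tau$ in $\mathcal C_\tau$ comes from a closed characteristic of $Y_\tau$ that is a $(p,q)$-torus knot. The only orbit of $H_0$ in $\mathcal C_0$ is $\kappa$.
\end{lemma}

\begin{proof}
A closed braid disjoint from $K$ winds equally around all the strands of $y_\tau$, so it violates \eqref{eq-winding}. This gives the first claim.

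A closed characteristic of $Y_0$ outside the inner tube has even linking number with $\gamma_0$, because $\gamma_0$ is homologous to $2\kappa$ in that tube. But $n$ is odd. Inside the inner tube, $\kappa$ is the only orbit with $p$ strands, and exactly one of its $p$ parametrizations satisfies \eqref{eq-winding}.
\end{proof}

\subsection{Continuation}
Consider the solutions $u:\R\times\R/p\Z\to\C$ of Floer's equation
\[ \partial_su+i\big(\partial_tu-X_{H_\tau}(t,u)\big)=0 \]
that have bounded image and satisfy $u(s,\cdot)\in\mathcal C_\tau$ for all $s$. Let $\mathcal M$ be the space of all such pairs $(\tau,u)$, with the $C^\infty_{\rm loc}$ topology. By elliptic estimates, a bound on $|u|$ gives bounds on all derivatives of $u$. In particular the action is bounded along $u$, and $u$ has finite energy.

\begin{lemma}\label{lem-compact}
The space $\mathcal M$ is compact.
\end{lemma}

\begin{proof}
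We first show that a bounded limit $(\tau,u)$ of elements of $\mathcal M$ belongs to $\mathcal M$. Since $H_\tau$ is $1$-periodic, each of the differences
\[ u(s,t)-y_\tau(t+j),\qquad u(s,t)-u(s,t+l) \]
satisfies an inequality $|\partial_sv+i\partial_tv|\leq C|v|$. By the similarity principle \cite{FHS}, such a function either vanishes identically or has only isolated zeros of positive local degree. A limit of nowhere vanishing functions has no zero of the second kind. So each difference vanishes everywhere or nowhere.

The first difference cannot vanish everywhere, because $u$ has period $p$ and $y_\tau$ does not. Hence the numbers $W_j(u(s,\cdot))$ are defined, and they satisfy \eqref{eq-winding}. If the second difference vanished everywhere for some $0<l<p$, we would have $W_l=W_0$, which is false. So every loop $u(s,\cdot)$ is admissible, and therefore lies in $\mathcal C_\tau$.

It remains to find a uniform bound on $|u|$. Suppose that $(\tau,u)\in\mathcal M$ and that $u$ leaves $B$. After passing to a limit of translates in $s$, we may assume that $|u|$ attains its supremum. Outside $B$ the map $u$ is holomorphic, so it is constant by the maximum principle. But constant loops are not admissible. Hence all solutions stay in $B$, and compactness follows.
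\end{proof}

We now use Floer's homology of an isolated invariant set \cite{Fl}. We regard $B$ as a subset of a large flat torus and use $\Z/2$ coefficients. An open set $\mathcal U$ of contractible loops is \emph{isolating} if the loops on finite-energy solutions contained in $\overline{\mathcal U}$ form a compact subset $S$ of $\mathcal U$. In this case, after any sufficiently small generic perturbation of the data, the orbits and solutions in $\mathcal U$ form a chain complex graded by the Conley--Zehnder index. Its homology depends only on $S$ and the unperturbed data, and it is constant along families for which $\mathcal U$ remains isolating. The perturbations here need only be $p$-periodic in time.

Let $S_\tau=\{u(0,\cdot)\mid(\tau,u)\in\mathcal M\}$. By Lemma \ref{lem-compact}, a small uniform neighborhood of $S_\tau$ is isolating for all $\tau'$ near $\tau$, and the set that it isolates is $S_{\tau'}$. Hence the homology of $S_\tau$ does not depend on $\tau$.

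For $\tau=0$, every solution converges to $\kappa$ at both ends, by Lemmas \ref{lem-orbits} and \ref{lem-compact}. It thus has zero energy, and $S_0=\{\kappa\}$. The orbit $\kappa$ is nondegenerate, and $\CZ_{\mathbb D}(\kappa)=3-2p$ by \eqref{eq-shift}. So the homology is $\Z/2$, in degree $3-2p$.

Consequently, arbitrarily small nondegenerate perturbations of $H_1$ have orbits of index $3-2p$ near $S_1$. In the limit we obtain an orbit of $H_1$ in $\mathcal C_1$. By lower semicontinuity, it has $\CZ_{\mathbb D}\leq3-2p$.

By Lemma \ref{lem-orbits} and \eqref{eq-shift}, this orbit gives a closed characteristic on $Y_1$ that is a $(p,q)$-torus knot and has index at most $3$. By Lemma \ref{lem-index}, its index is exactly $3$. This contradicts Theorem \ref{thm-main}, and the proof of Theorem \ref{thm-link} is complete. \qed

\end{document}
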